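\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
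\newcommand{\cV}{\mathcal V}
\newcommand{\Rt}{\widetilde{\mathcal R}}
\newcommand{\sI}{\mathsf I}
\newcommand{\sE}{\mathsf E}
\newcommand{\ttU}{\mathtt U}
\newcommand{\resc}{{}^{\tau}\!}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MTM}{MTM}

\begin{document}

\title{Irregular Hodge filtrations without rescalability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a canonical irregular Hodge filtration for every algebraic integrable mixed twistor $\cD$-module. It has the functoriality which Sabbah and Mochizuki established for rescalable objects. We also prove that the underlying $\cD$-module is always a direct summand of one coming from an exponential Hodge module. An explicit example shows that the filtration has no such extension in the analytic setting.
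\end{abstract}

\section{Introduction}

\subsection{Background}

\subsubsection{Irregular Hodge filtrations}

An integrable mixed twistor $\cD$-module \cite{S-pol,M-MTM} has an underlying module $\cM$ which depends on a parameter $\lambda$ and carries an action of $\lambda^2\partial_\lambda$. For a mixed Hodge module, $\cM$ is the Rees module of the Hodge filtration. In general $\cM$ is not a Rees module, and the definition provides no Hodge numbers.

Filtrations of Hodge type for exponentially twisted connections were introduced by Deligne \cite{DMR}, and developed by Sabbah, Yu and Esnault \cite{S-FL,Yu,ESY,SY}. Sabbah \cite{S-irr} placed them in a general theory by means of the substitution $\lambda\mapsto\lambda/\tau$ of Hertling and Sevenheck \cite{HS}. If the rescaled module $\resc\cM$ again underlies a mixed twistor $\cD$-module, its $V$-filtration along $\tau=0$ yields the irregular Hodge filtration $F^{\irr}$.

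Mochizuki \cite[Theorems 1.7 and 1.8]{M-res} completed the functoriality of this construction. For rescalable objects, $F^{\irr}$ is compatible with projective direct images, duality, external products and non-characteristic inverse images, and also with nearby and vanishing cycles in the regular case. He moreover identified the objects which are rescalable at both $\tau=0$ and $\tau=\infty$ with exponential Hodge modules \cite[Theorem 1.10]{M-res}, a relative form of a notion of Kontsevich and Soibelman \cite{KS}.

\subsubsection{The rescalability assumption}

Rescalability is a serious restriction. Already on a point, it asks that a twistor structure stay mixed and graded polarized at every scale, and that the resulting family be admissible. The later developments which we know, such as \cite{TS,QZ,Virk}, take place within the rescalable or exponential categories.

\subsection{Purposes of this paper}

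Our aim is to decide whether the rescalability assumption can be removed from Mochizuki's functoriality theorem. It can be removed on quasi-projective manifolds, and in particular on projective manifolds (\S\ref{ss:intro-F}). It cannot be removed on a disc (\S\ref{ss:intro-ex}). The positive result rests on a description of all algebraic integrable mixed twistor $\cD$-modules in terms of exponential Hodge modules (\S\ref{ss:intro-str}).

\subsection{The filtration and its functoriality}
\label{ss:intro-F}

\subsubsection{Notation}

For a quasi-projective manifold $X$, let $\sI(X)=\MTM^{\rm int}(X)^{\rm alg}$ be the category of algebraic integrable mixed twistor $\cD$-modules. For $\cT=((\cM',\cM'',C),W)$ we set
\[
 \cM(\cT)=\cM'',\qquad T=\cM''/(\lambda-1)\cM''.
\]
In the same way, the $\cD$-modules underlying $\cS,\cP,\cA,\ldots$ are written $S,P,A,\ldots$. Let $\sE(X)\subset\sI(X)$ be the full subcategory of rescalable objects. The filtration $F^{\irr}$ is defined on the larger class of objects which are rescalable at $0$. Both notions are recalled in \S\ref{ss:resc}.

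For an increasing filtration $F$ of $T$ indexed by $\R$, we set
$R_aT=\bigoplus_{j\in\Z}(F_{a+j}T)\lambda^j$,
and $R_{<a}T=R_{a-\epsilon}T$ for small $\epsilon>0$.

\subsubsection{Main theorem}

\begin{thm}
\label{thm:main}
For every quasi-projective manifold $X$ and every $\cT\in\sI(X)$, the $\cD_X$-module $T$ has a canonical good filtration $F$ indexed by $\R$, with the following properties.
\begin{itemize}
\item[\rm(i)] If $\cT$ is rescalable, or only rescalable at $0$, then $F=F^{\irr}$.
\item[\rm(ii)] Every morphism of $\sI(X)$ is strictly compatible with $F$.
\item[\rm(iii)] For a projective morphism $f:X\to Y$, we have $f^j_\dagger R_aT=R_a(f^j_\dagger T)$. In particular, the associated spectral sequence degenerates at $E_1$.
\item[\rm(iv)] $\DD(R_{<1-a}T)=R_a(\DD T)$.
\item[\rm(v)] $F_a(T_1\boxtimes T_2)=\sum_{b+c=a}F_bT_1\boxtimes F_cT_2$.
\item[\rm(vi)] If $f:Y\to X$ is non-characteristic for $T$, then $Lf^*R_aT=R_a(f^*T)$.
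\item[\rm(vii)] Suppose that $T$ is regular on $X$, with no condition at infinity. Then $R_aT$ is strictly specializable along every algebraic function $g$. The filtrations induced by $F$ on the nearby and vanishing cycles of $T$ are the filtrations $F$ of the nearby and vanishing cycles of $\cT$.
\end{itemize}
The filtration is determined by {\rm(i)}, {\rm(ii)}, {\rm(v)} and its values for $X=\pt$.
\end{thm}

The functors on $\sI$ are normalized so that they act on $\cM(\cT)$ by the functors of the same name in \cite[\S4]{M-res}. On a point, $F$ is given by an explicit construction (\S\ref{sec:point}). For a smooth object, (vi) says that the filtrations so obtained on the fibers form algebraic subbundles, and these satisfy Griffiths transversality.

\subsection{Comparison with exponential Hodge modules}
\label{ss:intro-str}

\begin{thm}[Theorem \ref{thm:split}, Corollaries \ref{cor:exp} and \ref{cor:crit}]
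\label{thm:str}
Let $\cT\in\sI(X)$.
\begin{itemize}
\item There exist $\cA\in\sI(\pt)$, $\cS\in\sE(X)$ and an epimorphism $\cA\boxtimes\cS\to\cT$ which splits on the underlying $\cD_X$-modules.
\item $T$ is a direct summand of $\pi^0_\dagger(M\otimes e^t)$, where $M$ underlies an algebraic mixed $\R$-Hodge module on $\C_t\times X$, and $\pi$ is the projection to $X$.
\item If $X$ is connected and $\cT$ is smooth, then $\cT$ is rescalable as soon as one of its fibers is rescalable.
\end{itemize}
\end{thm}

We do not decide whether ``a direct summand of'' can be replaced by ``isomorphic to'' in the second claim.

\subsection{Necessity of the assumptions}
\label{ss:intro-ex}

\begin{thm}[Proposition \ref{prop:disc}]
\label{thm:disc}
There is no way to attach filtrations to the integrable pure twistor $\cD$-modules on a point and on a disc so that {\rm(i)} and {\rm(vi)} hold.
\end{thm}

In \S\ref{ss:other}, we also see that integrability cannot be omitted from Theorem \ref{thm:main}, and that $F$ cannot be made to depend on $\cM(\cT)$ alone.

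\subsection{Outline and related arguments}

On a point, $F^{\irr}$ is a Harder--Narasimhan filtration (see \cite{SY,S-irr}). That filtration makes sense for all objects, but it is not exact on mixed ones. In \S\ref{sec:point}, we correct it by a normalized splitting of the weight filtration. The normalization starts from the twistor version of Deligne's splitting (see \cite[Corollary 4.5]{Bakker}).

In \S\ref{sec:simple}, we treat simple constituents by Mochizuki's existence theorem for wild harmonic metrics. The model is Simpson's characterization of variations of Hodge structure by a circle action \cite{Sim}. Homogeneous harmonic bundles appear in \cite[\S8.2]{M-res}, and the case of rigid connections on $\PP^1$ is \cite[Theorem 0.7]{S-irr}.

In \S\ref{sec:str}, we pass to mixed objects. We use universal extensions in the manner of D'Addezio--Esnault \cite{DE} and Jacobsen \cite{Jac}, Beilinson's gluing \cite{Bei}, and the observability of normal subgroups \cite{BHM}. In \S\ref{sec:F}, we deduce Theorem \ref{thm:main}. The splitting in Theorem \ref{thm:str} is what allows us to handle functors which are not exact.

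\section{Preliminary}

\subsection{Algebraic integrable mixed twistor $\cD$-modules}
\label{ss:MTM}

We use the sheaves $\cR_X$ and $\Rt_X=\cR_X\langle\lambda^2\partial_\lambda\rangle$ of \cite{M-res}. The graded pieces of the weight filtration are required to admit integrable polarizations. By the Malgrange extension \cite[Theorem 1.3, \S11.2]{M-res}, $\cM(\cT)$ is functorially an algebraic $\Rt_X$-module, regular along $\lambda=\infty$. The following facts are from \cite[Chapters 7, 11, 13, 14]{M-MTM}; see also \cite[\S\S4, 10.1, 11]{M-res}.

\begin{description}
\item[(T1)] $\sI(X)$ is abelian. The functors $\cM$ and $\Gr^W$ are exact, $\cT\mapsto T$ is exact and faithful, and $\cM(\cT)$ is flat over $\C[\lambda]$. Pure objects are semisimple. The category $\sI(\pt)$ is Tannakian, with fiber functor $\cA\mapsto A$.
\item[(T2)] The six operations for holonomic $\cD$-modules lift to $D^b\sI$. Kashiwara's equivalence and Beilinson's exact functors $\psi_g,\phi_g,\Xi_g$ lift to $\sI$. These functors commute with $\cA\boxtimes(-)$ for $\cA\in\sI(\pt)$, except that duality replaces $\cA$ by $\cA^\vee$. The object $\Xi_g\cT$ is an exact functor of $\cT|_{g\neq0}$, and $\cT$ is a subquotient of $\Xi_g\cT\oplus\phi_g\cT$.
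\item[(T3)] Every object is smooth on a dense open subset. Smooth objects have tensor products and duals. If $\cV$ is smooth on a connected manifold, the subbundle of $V$ spanned by the global flat sections underlies a constant subobject of $\cV$.
\end{description}
The last assertion is the theorem of the fixed part. It is given by the adjunction morphism $a^*a_*\cV\to\cV$ in the lowest degree, where $a$ is the map to a point.

\subsection{Wild harmonic bundles}

Let $(E,\theta,h)$ be a harmonic bundle on a quasi-projective manifold $Z$, with unitary connection $\nabla^u$. It defines a holomorphic bundle $\cE$ on $\C_\lambda\times Z$, with the relative connection $\nabla^u+\lambda^{-1}\theta+\lambda\theta^\dagger$. If the harmonic bundle is wild at infinity, $\cE$ has a canonical meromorphic prolongation $\cQ\cE$. Its fiber at $\lambda=1$ is an algebraic flat bundle on $Z$. We use the following results.

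\begin{description}
\item[(H1)] Wild harmonic bundles correspond, through $\cQ\cE$, to smooth algebraic polarized pure twistor $\cD$-modules of weight $0$ \cite[Theorem 19.1.3]{M-wild}. By its construction, $\cQ\cE$ commutes with isomorphisms, and with restriction to the general fiber of a map to a curve. For $|a|=1$, replacing $\theta$ by $a\theta$ amounts to substituting $\lambda/a$ for $\lambda$.
\item[(H2)] Call the harmonic bundle $\sqrt{-1}\R$-wild if the residues of the eigenvalues of $\theta$ are purely imaginary. The category of these is equivalent to that of semisimple algebraic flat bundles. For a simple flat bundle, the metric is unique up to a positive constant \cite[Theorem 1.4.4, Chapter 16]{M-wild}.
\item[(H3)] For an integrable object those residues vanish (\cite[\S7]{M-TERP}, \cite[\S5.2]{M-res}). Conversely, if $\cQ\cE$ is an $\Rt$-module compatibly with the pairing defined by $h$, then it defines a pure object of $\sI(Z)$ \cite[Chapter 10]{M-MTM}.
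\end{description}

\subsection{Rescalable objects}
\label{ss:resc}

\subsubsection{The category $\sE(X)$}

An object $\cN\in\sI(\C^*_\tau\times X)$ is \emph{homogeneous} if, over affine open subsets of $X$, its two $\Rt$-modules are spanned by eigenvectors of $\lambda\partial_\lambda+\tau\partial_\tau$ with integer eigenvalues. Let $\ttU\cN\in\sI(X)$ be its restriction to the non-characteristic hypersurface $\tau=1$.

\begin{df}
$\sE(X)$ is the essential image of $\ttU$. Its objects are called rescalable.
\end{df}

This is the definition of \cite[\S11.4]{M-res}, without real structures. The sum of an object and its conjugate has a real structure. Hence the results there show that $\ttU$ is exact and fully faithful, and that every rescalable object is a direct summand of a real one.

\begin{lem}
\label{lem:E}
$\sE(X)$ is stable under subquotients in $\sI(X)$. The functors in {\rm(T2)} preserve rescalability. For a composite of derived direct images, this means that all the cohomology objects are rescalable.
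\end{lem}
\pf
A $\lambda$-saturated $\Rt$-submodule of a homogeneous module is stable under $\lambda\partial_\lambda+\tau\partial_\tau$. Hence homogeneous objects are stable under subquotients. If $\cN$ is simple, then $\cN$ and $\ttU\cN$ are pure. Since $\End(\ttU\cN)=\C$, the semisimple object $\ttU\cN$ is simple.

For general $\cN$, a simple subobject of $\ttU\cN$ is therefore isomorphic to the image of a constituent of $\cN$, and its inclusion lifts by full faithfulness. Induction on the length gives the first claim. The second is proved in \cite[\S\S10.4, 11.4]{M-res} for real objects, and it passes to direct summands.
\qed

\subsubsection{The filtration $F^{\irr}$}

Let $\overline X$ be a projective completion of $X$ whose boundary $D$ is a hypersurface.

\begin{df}
$\cT\in\sI(X)$ is rescalable at $0$ if there is an object of $\MTM^{\rm int}(\C_\tau\times\overline X;\C_\tau\times D)$ whose second module restricts on $\tau\ne0$ to $\resc\cM(\cT)$, compatibly with the weight filtrations up to a shift.
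\end{df}

This condition appears in \cite[\S6.5.7]{M-res}. It holds for rescalable objects, and for the irregular mixed Hodge modules of \cite{S-irr} on a projective manifold. Under it, $\resc\cM(\cT)$ has a $V$-filtration along $\tau=0$. We index this filtration so that $-\tau\partial_\tau-a$ is nilpotent on $\Gr^V_a$, which shifts the indices of \cite{M-res}. The modules $\Gr^V_a$ have no $\lambda$-torsion, and each $V_a$ is flat over the $(\lambda,\tau)$-plane \cite[Theorem 1.5]{M-res}. The filtration $F^{\irr}$ is defined by
\begin{equation}
\label{eq:irr}
 V_a\bigl(\resc\cM(\cT)\bigr)\big|_{\lambda=\tau}
 =\mbox{the Rees module of }F^{\irr}_{a+\bullet}T .
\end{equation}
With our indices, $F^{\irr}$ is the Hodge filtration for a mixed Hodge module.

\begin{prop}[Sabbah, Mochizuki]
\label{prop:known}
Properties {\rm(ii)--(vii)} of Theorem {\rm\ref{thm:main}} hold for $F^{\irr}$ on rescalable objects. If $\cT$ is rescalable at $0$, so is $\Gr^W\cT$, and its filtration $F^{\irr}$ is induced by that of $\cT$.
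\end{prop}

See \cite[Theorem 0.3]{S-irr} and \cite[\S\S6.5--6.8, 7.3, 11.3]{M-res}. Strictness is asserted here only for morphisms whose rescalings are morphisms of mixed twistor $\cD$-modules.

\begin{lem}
\label{lem:at0}
Rescalability at $0$ is preserved by restriction to Zariski open subsets, by Kashiwara's equivalence, and by nearby and vanishing cycles.
\end{lem}
\pf
On the underlying modules, these functors commute with rescaling; see \cite[Lemma 6.1]{M-res} and its proof. The first two preserve $W$. On nearby and vanishing cycles, $W$ is a shift of the relative monodromy filtration. This is determined by the filtered $\Rt$-module, so it also commutes with rescaling.
\qed

\section{The $0$-dimensional case}
\label{sec:point}

\subsection{The Harder--Narasimhan filtration}

Let $\cA\in\sI(\pt)$. Put $\cM=\cM(\cA)$ and $\cG=\cG(\cA)=\cM[\lambda^{-1}]$. The connection on $\cG$ is regular at $\infty$. Let $V_a\cG$ be the $\C[\lambda^{-1}]$-lattice, stable under $\lambda\partial_\lambda$, such that the eigenvalues of $\lambda\partial_\lambda$ on $V_a/\lambda^{-1}V_a$ have real parts in $(a-1,a]$. These Deligne lattices are exact in $\cA$, and the filtration $V$ is compatible with $\otimes$ and $\Hom$. We set
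\[
 F^{\HN}_aA=\mbox{the image of }\cM\cap V_a\cG\mbox{ in }A=\cM/(\lambda-1)\cM.
\]

The spaces $\cM\cap V_a\cG$ are finite dimensional, and vanish for $a\ll0$. The graded $\C[\lambda]$-module $\Gr^V\!\cM$ is torsion-free and bounded below, hence free. Lifting a homogeneous basis, we obtain a basis $(m_i)$ of $\cM$ and real numbers $a_i$ such that
\[
 V_a\cG=\bigoplus_{a_i+j\le a}\C\,\lambda^jm_i .
\]
We call it an \emph{adapted basis}. Then $F^{\HN}_aA$ is spanned by the $m_i(1)$ with $a_i\le a$. Tensor products and duals of adapted bases are adapted. Hence $F^{\HN}$ is compatible with tensor products and duals. We also have
\begin{equation}
\label{eq:dim}
 \dim(\cM\cap V_a\cG)=\sum_{j\ge0}\dim F^{\HN}_{a-j}A.
\end{equation}

\begin{lem}
\label{lem:HN}
If $\cA$ is rescalable at $0$, then $F^{\HN}=F^{\irr}$.
\end{lem}
\pf
The sheaf $V_a(\resc\cM)$ is locally free on $\C^2$. The sections $\tau^{-\lfloor a-a_i\rfloor}\cdot\resc m_i$ form a frame on $\{\tau\neq0\}$ and on $\{\lambda\ne0\}$, and hence on $\C^2$. By (\ref{eq:irr}), $F^{\irr}_aA$ is spanned by the $m_i(1)$ with $a_i\le a$.
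\qed

We shall prove the following theorem in \S\ref{ss:pf-point}.

\begin{thm}
\label{thm:point}
The fiber functor of $\sI(\pt)$ has a canonical filtration $F$, compatible with tensor products and duals, for which all morphisms are strict. We have $F=F^{\HN}$ on a class of objects, called split, which contains the pure objects and the objects rescalable at $0$. This class is stable under sums, tensor products, duals and subquotients.
\end{thm}

\subsection{Normalized splittings}

We regard $\cA$ as a filtered vector bundle on $\PP^1$ with a meromorphic connection \cite[\S1.1]{S-irr}. Its restriction to $\C_\lambda$ is $\cM^{\rm an}$. If $\cB$ is pure of weight $w$, we set $B^\circ=H^0(\PP^1,\cB(-w\infty))$. Then $\cM(\cB)^{\rm an}=B^\circ\otimes\cO_{\C}$.

\subsubsection{Deligne's splitting}

Consider the vector bundle
\[
 \cA^{(w)}=W_w\cA(-w\infty)+\sum_{k\ge1}W_{w-k}\cA\bigl((k-1-w)\infty\bigr).
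\]
Its top graded piece is trivial, and the others are sums of copies of $\cO(-1)$. Hence $H^0(\PP^1,\cA^{(w)})\simeq(\Gr^W_w\cA)^\circ$. These isomorphisms define a holomorphic splitting of $W$,
\[
 \sigma:\Gr^W\!\cM^{\rm an}\longrightarrow\cM^{\rm an}.
\]
It is functorial. It is compatible with tensor products, because $\cA_1^{(w_1)}\otimes\cA_2^{(w_2)}\subset(\cA_1\otimes\cA_2)^{(w_1+w_2)}$.

\subsubsection{A functorial complement}

Let $\cB$ be pure. Completion at $\lambda=0$ gives $\cG(\cB)\subset B^\circ((\lambda))$. Let $L_j\subset B^\circ$ be the space of coefficients of $\lambda^j$ in the elements of $V_0\cG(\cB)\cap\lambda^j\cM(\cB)$. It vanishes for $j\gg0$. A polarization gives a Hermitian metric on $B^\circ$, and we set
\[
 \cC(\cB)=\Bigl\{\sum b_j\lambda^j\in B^\circ((\lambda))\ \Big|\ b_j\perp L_j\mbox{ for all }j\Bigr\}.
\]

\begin{lem}
\label{lem:C}
$\cC(\cB)$ is independent of the polarization, and is preserved by morphisms of pure objects. We have
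\[
 B^\circ((\lambda))=V_0\cG(\cB)\oplus\cC(\cB),
\]
and both projections preserve $B^\circ[[\lambda]]$.
\end{lem}
\pf
The adjoint of a morphism of polarized objects is again a morphism, so it preserves the spaces $L_j$. Hence the morphism preserves the spaces $L_j^\perp$. Applied to the identity, this also gives the independence.

The leading coefficient of a non-zero element of the intersection would lie in $L_j\cap L_j^\perp$. So the sum is direct. Given a series, we subtract elements of $V_0\cG\cap\lambda^j\cM$, for increasing $j$, to bring its $j$-th coefficient into $L_j^\perp$. Only finitely many steps are needed, and they introduce no lower power of $\lambda$.
\qed

\subsubsection{Existence and uniqueness}

A \emph{$V$-splitting} of $\cA$ is a $\C[\lambda^{\pm1}]$-linear splitting $s:\Gr^W\cG\to\cG$ of $W$ which preserves $V$. By the exactness of $V_a$, we can lift adapted bases of the $\Gr^W_w\cA$. Thus $V$-splittings exist, and their inverses also preserve $V$. After completion at $\lambda=0$, we write
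\[
 s=\sigma\exp\xi,\qquad \xi=\sum_{k\ge1}\xi_k,\qquad
 \xi_k\in(\Gr^W_{-k}\End\cA)^\circ((\lambda)).
\]
We say that $s$ is \emph{normalized} if $\xi_k\in\cC(\Gr^W_{-k}\End\cA)$ for all $k$.

\begin{prop}
\label{prop:norm}
Every $\cA$ has a unique normalized splitting $s_\cA$. It is compatible with morphisms, tensor products and duals. If some $V$-splitting maps $\Gr^W\!\cM$ into $\cM$, then so does $s_\cA$.
\end{prop}
\pf
Suppose that $\xi_1,\ldots,\xi_{k-1}$ satisfy the condition. Let $\eta$ be the component of $\xi_k$ in $V_0\cG$. Replacing $s$ by $s\exp(-\eta)$ does not change $\xi_1,\ldots,\xi_{k-1}$, and replaces $\xi_k$ by $\xi_k-\eta$. This proves the existence. If $s$ maps $\Gr^W\!\cM$ into $\cM$, then $\xi_k$ and $\eta$ have no pole at $0$. This proves the last claim.

Let $\varphi:\cA\to\cA'$ be a morphism, and put $\bar\varphi=\Gr^W\varphi$. Let $s=\sigma e^{\xi}$ and $s'=\sigma e^{\xi'}$ be normalized splittings of $\cA$ and $\cA'$. We set $\delta=\bar\varphi\xi-\xi'\bar\varphi$. By Lemma \ref{lem:C}, its component $\delta_k$ of degree $-k$ lies in $\cC(\Gr^W_{-k}\Hom(\cA,\cA'))$. Since $\sigma$ is functorial,
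\[
 s'^{-1}\varphi s=e^{-\xi'}\bar\varphi e^{\xi}
 =\bar\varphi+\int_0^1e^{-t\xi'}\delta e^{t\xi}\,dt .
\]
If $\delta\ne0$, take the least $k$ with $\delta_k\neq0$. The component of degree $-k$ of the right hand side is $\delta_k$. The left hand side is algebraic and preserves $V$, so $\delta_k\in V_0\cG$. This contradicts Lemma \ref{lem:C}. Hence $\varphi s=s'\bar\varphi$. This gives the functoriality, and for $\varphi=\mathrm{id}$ the uniqueness.

Finally, $s\otimes s'=\sigma\exp(\xi\otimes1+1\otimes\xi')$ is normalized by Lemma \ref{lem:C}. Compatibility with duals follows from the functoriality for the evaluation morphism.
\qed

\subsection{Proof of Theorem \ref{thm:point}}
\label{ss:pf-point}

We evaluate $s_\cA$ at $\lambda=1$, and define
\[
 F_aA=s_\cA(1)\Bigl(\bigoplus_wF_a^{\HN}\Gr^W_wA\Bigr).
\]
A short exact sequence splits after applying $\Gr^W$, by (T1). Hence the first claim follows from Proposition \ref{prop:norm}.

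We call $\cA$ \emph{split} if $s_\cA$ maps $\Gr^W\!\cM$ into $\cM$. Then $s_\cA$ identifies $(\Gr^W\!\cM,V)$ with $(\cM,V)$, so that $F=F^{\HN}$. Pure objects are split, and the stability properties follow from Proposition \ref{prop:norm}.

Suppose that $\cA$ is rescalable at $0$. By Proposition \ref{prop:known}, Lemma \ref{lem:HN} and (\ref{eq:dim}), the dimension of $\cM\cap V_a$ is the sum of those of the spaces $\Gr^W_w\cM\cap V_a$. Hence all the maps $W_w\cM\cap V_a\to\Gr^W_w\cM\cap V_a$ are surjective. Lifting adapted bases, we obtain a $V$-splitting which maps $\Gr^W\!\cM$ into $\cM$. By Proposition \ref{prop:norm}, $\cA$ is split.
\qed

\section{Simple constituents}
\label{sec:simple}

In this section, we prove the following proposition.

\begin{prop}
\label{prop:simple}
Let $Z$ be connected, and let $\cT\in\sI(Z)$. After replacing $Z$ by a dense open subset, every simple subquotient of $T$ underlies a smooth rescalable object.
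\end{prop}

\subsection{Reduction}

We pass to $\Gr^W_w\cT$, shrink $Z$, and twist by a constant object of rank one. Thus we may assume that $Z$ is affine, and that $\cT$ is smooth, pure of weight $0$ and polarized. Let $(E,\theta,h)$ be the corresponding harmonic bundle. By (H2) and (H3), every simple subquotient of $T$ comes from an irreducible orthogonal summand of $E$.

Let $p$ be the projection of $\cQ\cE$ onto such a summand. It is $\cR$-linear and self-adjoint for the pairing. Hence $p\circ\lambda^2\partial_\lambda$ defines an $\Rt$-module structure on the summand, compatible with the pairing. By (H3), we may assume that $T$ is simple.

The full flat connection of $\cE$ has the form
\begin{equation}
\label{eq:UQ}
 \nabla^u+\lambda^{-1}\theta+\lambda\theta^\dagger
 +(\lambda^{-1}U-Q-\lambda U^\dagger)\frac{d\lambda}{\lambda}.
\end{equation}
Here $Q$ is self-adjoint, $U$ is holomorphic, and $[U,\theta]=0$ (\cite{Her}, \cite[\S7.2]{S-pol}). We keep the same symbols for the pull backs of $E$, $h$ and $\nabla^u$.

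\subsection{Cauchy data}

Set $Y=\C^*_\tau\times Z$ and $\Sigma=\{|\tau|=1\}\subset Y$. On $\Sigma$ we write $\tau=e^{i\vartheta}$. The \emph{Cauchy data} of a harmonic bundle on $Y$ consist of its restriction to $\Sigma$ as a Hermitian bundle with a unitary connection, together with the values of the Higgs field at the points of $\Sigma$, including the $d\tau$-component.

\begin{lem}
\label{lem:Cauchy}
An isomorphism of Cauchy data extends uniquely to an isomorphism of harmonic bundles on $Y$.
\end{lem}
\pf
The given isomorphism is flat on $\Sigma$ for the connections $\nabla=\nabla^u+\theta+\theta^\dagger$. It extends uniquely to a flat isomorphism on $Y$, by radial parallel transport. So we have two pluri-harmonic metrics on one flat bundle. They agree along $\Sigma$. Their first derivatives also agree along $\Sigma$, because $\nabla h$ is determined by $h$ and $\theta+\theta^\dagger$.

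On each curve $\C^*\times\{z\}$, both metrics are real analytic. In a flat frame they satisfy an equation which expresses $\partial_\tau\partial_{\bar\tau}h$ through $h$ and its first derivatives. Hence they have the same Taylor series along the unit circle, and they coincide.
\qed

\begin{lem}
\label{lem:ext-harm}
There exists a wild harmonic bundle $(\widetilde E,\widetilde\theta,\widetilde h)$ on $Y$ with the Cauchy data
\begin{equation}
\label{eq:data}
 \bigl(E,\ h,\ \nabla^u+iQ\,d\vartheta,\ \tau\theta-U\,d\tau\bigr).
\end{equation}
\end{lem}
\pf
We regard $\cM(\cT)[\lambda^{-1}]$ as an algebraic flat bundle $V$ on $Y$, by setting $\tau=\lambda^{-1}$. It is simple, since its restriction to $\tau=1$ is simple. By (H2), it comes from a $\sqrt{-1}\R$-wild harmonic bundle $(\widetilde E,\widetilde\theta,\widetilde h)$.

For $|\tau|=1$, the flat bundle $V|_{\{\tau\}\times Z}$ comes from $(E,\tau\theta,h)$. This harmonic bundle is irreducible, and it is $\sqrt{-1}\R$-wild by (H3). By (H1) and (H2), we have $\widetilde h=c(\tau)h$ on $\{\tau\}\times Z$ for all but finitely many such $\tau$, with $c(\tau)>0$. By continuity this holds on all of $\Sigma$, and $c$ is smooth.

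We identify $E$ isometrically with $\widetilde E|_\Sigma$ by multiplication by $c^{-1/2}$. By (\ref{eq:UQ}), the flat connection on $\Sigma$ becomes
\[
 \bigl(\nabla^u+iQ\,d\vartheta\bigr)
 +\bigl(\tau\theta+\bar\tau\theta^\dagger
 -i(\tau U-\bar\tau U^\dagger)\,d\vartheta-\tfrac12d\log c\bigr).
\]
The first term is unitary and the second is self-adjoint. Hence the first is the unitary connection of $\widetilde E$ on $\Sigma$. Moreover $\widetilde\theta=\tau\theta+\Theta\,d\tau/\tau$ along $\Sigma$, where
\[
 i(\Theta-\Theta^\dagger)=-i(\tau U-\bar\tau U^\dagger)-\tfrac12\partial_\vartheta\log c .
\]

Fix $\tau$ with $|\tau|=1$, and set $B=\Theta+\tau U$. It is holomorphic on $Z$ and commutes with $\theta$. By the last formula, $B-B^\dagger$ is a constant scalar. Thus $B^\dagger$ is also holomorphic and commutes with $\theta$. Hence $B$ is an endomorphism of the irreducible harmonic bundle $E$, and it is a scalar $b(\tau)$.

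The form $\tr\widetilde\theta$ is algebraic, by wildness. Taking the trace of $B$ at a fixed point of $Z$, we see that $b$ is a Laurent polynomial. We replace $\widetilde\theta$ by $\widetilde\theta-b(\tau)\,d\tau/\tau$. This is a twist by a wild harmonic bundle of rank one, and the result has the Cauchy data (\ref{eq:data}).
\qed

\subsection{Proof of Proposition \ref{prop:simple}}

For $|a|=1$, let $\rho_a(\tau,z)=(a\tau,z)$. By (\ref{eq:data}), the harmonic bundles $\rho_a^*(\widetilde E,\widetilde\theta,\widetilde h)$ and $(\widetilde E,a\widetilde\theta,\widetilde h)$ have the same Cauchy data. Lemma \ref{lem:Cauchy} gives an isomorphism between them. These isomorphisms satisfy the cocycle condition, by uniqueness. They are real analytic in $a$, since they are obtained by parallel transport.

Let $\widetilde\cE$ be the bundle on $\C_\lambda\times Y$ associated with $\widetilde E$. We have lifted the action $(\lambda,\tau)\mapsto(a\lambda,a\tau)$ of $S^1$ to $\widetilde\cE$, preserving the relative connection and the pairing. Let $iL$ be the infinitesimal generator of the action on holomorphic sections. We put
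\[
 \nabla_{\lambda\partial_\lambda}=L-\nabla_{\tau\partial_\tau}.
\]
This operator commutes with the relative connection, and $\lambda\nabla_{\lambda\partial_\lambda}$ preserves $\widetilde\cE$. It is compatible with the pairing, because the action and the connection along $\partial_\vartheta$ both are.

Let us check that $L$ preserves the prolongation $\cQ\widetilde\cE$ on $\C_\lambda\times\PP^1\times\overline Z$. (See \cite[\S7]{M-TERP} for a general result of this kind.) By Hartogs' theorem, it is enough to work near general points of the boundary. If $m$ is a local section of $\cQ\widetilde\cE$, so is $a^*m$ for $a$ near $1$, by (H1). The Laurent coefficients of $a^*m$ in a meromorphic frame are real analytic in $a$. Some bound on the pole order holds for uncountably many $a$, and hence for all $a$ near $1$. Thus $Lm$ is meromorphic. By (H3), we obtain a pure object $\cN\in\sI(Y)$, both of whose modules are $\cQ\widetilde\cE$.

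By the functoriality of the Malgrange extension, $S^1$ acts on the space $\Gamma$ of algebraic global sections of $\cM(\cN)$. This space has countable dimension. For $m\in\Gamma$, some finite dimensional subspace therefore contains $a^*m$ for uncountably many $a$. By analyticity, it contains $a^*m$ for all $a$. Hence $\Gamma$ is spanned by eigenvectors of $L$ with integer eigenvalues, that is, $\cN$ is homogeneous.

The harmonic bundle of $\ttU\cN$ is $(E,\theta,h)$. By (H1), the $\cD$-module underlying $\ttU\cN$ is $T$.
\qed

\section{Induced objects}
\label{sec:str}

An object $\cA\boxtimes\cS$ with $\cA\in\sI(\pt)$ and $\cS\in\sE(X)$ is called \emph{induced}. A finite sum of induced objects is a direct summand of an induced object. We shall prove the following theorem in \S\ref{ss:pf-split}.

\begin{thm}
\label{thm:split}
For any $\cT\in\sI(X)$, there exist induced objects and morphisms
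\begin{equation}
\label{eq:pres}
 \cP=\cA\boxtimes\cS\longrightarrow\cT\longrightarrow\cP'=\cA'\boxtimes\cS'
\end{equation}
such that $P\to T$ is a split epimorphism and $T\to P'$ is a split monomorphism of $\cD_X$-modules. We may assume that every simple subquotient of $S\oplus S'$ is a subquotient of $T$.
\end{thm}

\subsection{Test functors}

Let $x\in X$. Let $g_1,\ldots,g_n$ be \'etale coordinates on an affine neighborhood of $x$, whose only common zero is $x$. Restrict to this neighborhood, and apply successively either $\psi_{g_i}$ or $\phi_{g_i}$, for $i=1,\ldots,n$. The result is supported at $x$, and we obtain an exact functor $\omega:\sI(X)\to\sI(\pt)$. We call it a \emph{test functor}. It lifts an exact functor on holonomic $\cD$-modules, and commutes with $\cA\boxtimes(-)$. It preserves rescalability, and also rescalability at $0$.

A set $\Omega$ of test functors \emph{detects} a holonomic module $M$ if each simple subquotient of $M$ survives under some $\omega\in\Omega$. Then a morphism $\varphi$ with target $M$ is zero as soon as $\omega(\varphi)=0$ for all $\omega\in\Omega$.

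Every $M$ is detected by a finite set. Indeed, for a simple module, take a general point of its support. Apply first $\phi$ for coordinates which define the support, and then $\psi$ for the others. A flat bundle on a connected manifold is detected by its fiber at any one point.

\begin{lem}
\label{lem:factor}
Let $\varphi:\cA\boxtimes\cT_1\to\cT_2$ be a morphism, and let $\Omega$ be a finite set detecting $T_2$. Let $\overline\cA$ be the image of the induced morphism
\[
 \cA\longrightarrow\bigoplus_{\omega\in\Omega}(\omega\cT_1)^\vee\otimes\omega\cT_2 .
\]
Then $\varphi$ factors through $\overline\cA\boxtimes\cT_1$.
\end{lem}
\pf
Let $\cA_0$ be the kernel of $\cA\to\overline\cA$. The restriction of $\varphi$ to $\cA_0\boxtimes\cT_1$ is annihilated by every $\omega\in\Omega$.
\qed

\subsection{Extensions of flat bundles}

Let $Z$ be connected. In this subsection, we consider algebraic flat bundles on dense open subsets of $Z$, and we shrink these subsets freely. A flat bundle is \emph{of exponential origin} if it underlies a rescalable object. This class is stable under sums, tensor products and duals.

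\begin{lem}
\label{lem:univ}
Let $0\to N\to V\to\cO\to0$ be exact, with $N$ of exponential origin. Then $V$ embeds in a flat bundle of exponential origin.
\end{lem}
\pf
We use relative cohomology with a moving point, as in Beilinson's description of the unipotent fundamental group (see \cite[\S3]{DG}). We may assume that the extension is defined on $Z$ and is not split.

We work with the six operations for holonomic $\cD$-modules, and $a$ denotes the map to a point. We shift all flat bundles so that $\cO$ is $a^*\C$, and count degrees accordingly. Choose $z_0\in Z$, and let $j_0:Z'=Z\setminus\{z_0\}\to Z$. Set $N_0=j_{0!}j_0^*N$ and $C=a_*N_0$. The exact sequence
\[
 0\to H^0(C)\to H^0(a_*N)\to N_{z_0}\to H^1(C)\to H^1(a_*N)\to0
\]
shows that $H^0(C)=0$, and that the class of $V$ lifts to a non-zero $c\in H^1(C)$.

Let $p$ and $q$ be the projections of $Z\times Z'$ to $Z$ and $Z'$. Let $j$ be the inclusion of the complement of the union of $\{z_0\}\times Z'$ and the diagonal. By the K\"unneth formula, $q_*p^*N_0=a^*C$. Restriction to the diagonal gives a triangle on $Z'$,
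\[
 q_*j_!j^*p^*N\longrightarrow a^*C\stackrel{\epsilon}{\longrightarrow}N\stackrel{+1}{\longrightarrow},
\]
where $\epsilon$ is the adjunction morphism. The first cohomology $V'$ of $q_*j_!j^*p^*N$ is therefore an extension
\[
 0\longrightarrow N\longrightarrow V'\longrightarrow H^1(C)\otimes\cO\longrightarrow0.
\]
It is of exponential origin by Lemma \ref{lem:E}.

The composite $\epsilon\circ a^*c:\cO[-1]\to N$ is the class of $V$. Completing to a morphism of triangles, we obtain $V\to V'$. It is the identity on $N$, and it is $c$ on the quotient. Hence it is injective.
\qed

\begin{lem}
\label{lem:embed}
If all the simple subquotients of a flat bundle $V$ are of exponential origin, then $V$ embeds in a flat bundle of exponential origin.
\end{lem}
\pf
We use induction on the length. Take an exact sequence $0\to N\to V\to M\to0$ with $M$ simple. After a push-out, we may assume that $N$ is of exponential origin.

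Let $V_1\subset M^\vee\otimes V$ be the inverse image of $\cO\cdot\mathrm{id}_M$. By Lemma \ref{lem:univ}, $V_2=M\otimes V_1$ embeds in a flat bundle $S$ of exponential origin. The evaluation $V_2\to V$ is surjective. Let $K$ be its kernel, of rank $r$. The exterior product gives embeddings
\[
 \det K\subset S^{\otimes r},\qquad
 \det K\otimes V\subset{\textstyle\bigwedge^{r+1}}V_2\subset S^{\otimes(r+1)}.
\]
By the first one and Proposition \ref{prop:simple}, $\det K$ is of exponential origin. The second one then proves the lemma.
\qed

\begin{prop}
\label{prop:subq}
Every $\cT\in\sI(X)$ is a subquotient of an induced object.
\end{prop}
\pf
First let $\cV$ be smooth on a connected manifold $Z$. We apply Proposition \ref{prop:simple} and Lemma \ref{lem:embed} to $V^\vee$. After shrinking $Z$, we obtain a smooth $\cS\in\sE(Z)$ and a surjection $S\to V$. By (T3) for $\cS^\vee\otimes\cV$, the space $\Hom_\cD(S,V)$ underlies an object $\cA\in\sI(\pt)$, and the evaluation is a morphism $\cA\boxtimes\cS\to\cV$. It is an epimorphism.

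In general, $\cT$ embeds in $\bigoplus j_{k*}j_k^*\cT$, where the $j_k$ form a finite affine open covering. The functors $j_{k*}$ are exact and preserve induced objects. So we may assume that $X$ is affine.

We use Noetherian induction on the support. By the smooth case and Kashiwara's equivalence, there is a function $g$, not vanishing identically on the support, such that $\cT|_{g\ne0}$ is a quotient of an induced object. Then $\Xi_g\cT$ is a quotient of an induced object. The induction hypothesis applies to $\phi_g\cT$, and we conclude by (T2).
\qed

\subsection{Proof of Theorem \ref{thm:split}}
\label{ss:pf-split}

By duality, it is enough to construct $\cP$. By Proposition \ref{prop:subq}, we can write
\[
 \cT=\cT_1/\cT_0,\qquad \cT_0\subset\cT_1\subset\cB\boxtimes\cS_0,
\]
with $\cB\in\sI(\pt)$ and $\cS_0\in\sE(X)$. Let $G$ be the Tannaka group of $\sI(\pt)$. By Lemma \ref{lem:E}, there is a normal subgroup $K\subset G$ such that $\sE(\pt)$ consists of the representations on which $K$ acts trivially.

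\begin{lem}
\label{lem:stable}
For $k\in K$, the automorphism $k\otimes1$ of $B\otimes S_0$ preserves $T_0$ and $T_1$.
\end{lem}
\pf
Let $\omega$ be a test functor. Then $\omega T_i$ is a subrepresentation of $B\otimes\omega S_0$, and $K$ acts trivially on $\omega S_0$. Hence $\omega$ annihilates the morphism $T_i\to(B\otimes S_0)/T_i$ induced by $k\otimes1$. Since $\omega$ is arbitrary, this morphism is zero.
\qed

Let $G_B$ and $K_B$ be the images of $G$ and $K$ in $\mathrm{GL}(B)$. Let $\Lambda\subset\End(B)$ be the linear span of $K_B$. The regular maps $u:G_B\to\Lambda$ satisfying
\[
 u(kg)=k\,u(g)\qquad(k\in K_B)
\]
are the sections of a vector bundle on $K_B\backslash G_B$. This quotient is affine, because $K_B$ is normal. Hence there is such a map with $u(1)=\mathrm{id}_B$.

Choose a finite dimensional subspace $A\subset\cO(G_B)$, stable under left translations, which contains the coefficients of $u$. It defines $\cA\in\sI(\pt)$. We regard $u$ as a linear map $B\to A\otimes B$. The equivariance says that its image lies in $(A\otimes B)^K$. We set
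\[
 \cS_1=(\cA\boxtimes\cT_1)\cap\bigl((\cA\otimes\cB)^K\boxtimes\cS_0\bigr),
\]
and let $\cS$ be the image of $\cS_1$ in $\cA\boxtimes\cT$. Both are rescalable by Lemma \ref{lem:E}. Since $S\subset A\otimes T$, its simple subquotients are subquotients of $T$.

By Lemma \ref{lem:stable}, $u\otimes1$ maps $T_i$ into $A\otimes T_i$. Hence it maps $T_1$ into $S_1$, and induces a $\cD_X$-linear map $\bar u:T\to S$. Let $e\in A^\vee$ be the evaluation at $1\in G_B$. Then $(e\otimes1)\bar u=\mathrm{id}_T$.

The inclusion $\cS\subset\cA\boxtimes\cT$ corresponds to a morphism $\cA^\vee\boxtimes\cS\to\cT$. On the underlying $\cD_X$-modules, it has the section $t\mapsto e\otimes\bar u(t)$.
\qed

\begin{cor}
\label{cor:exp}
$T$ is a direct summand of $\pi^0_\dagger(M\otimes e^t)$, where $M$ underlies an algebraic mixed $\R$-Hodge module on $\C_t\times X$.
\end{cor}
\pf
$T$ is a direct summand of a sum of copies of $S$, and $\cS$ is a direct summand of a real rescalable object. By \cite[\S11.4.5]{M-res}, the $\cD$-module underlying a real rescalable object has the stated form.
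\qed

\begin{cor}
\label{cor:crit}
Let $\Omega$ be a finite set of test functors detecting $T$. Then $\cT$ is rescalable if and only if $\omega\cT$ is rescalable for all $\omega\in\Omega$.
\end{cor}
\pf
If the condition holds, Lemma \ref{lem:factor} allows us to take $\cA\in\sE(\pt)$ in (\ref{eq:pres}). Then $\cT$ is a quotient of a rescalable object. The converse is contained in Lemma \ref{lem:E}.
\qed

\section{Irregular Hodge filtrations}
\label{sec:F}

In this section, we prove Theorem \ref{thm:main}.

\subsection{Construction}

For an induced object $\cA\boxtimes\cS$, we set
\begin{equation}
\label{eq:prod}
 F_a(A\otimes S)=\sum_{b+c=a}F_bA\otimes F^{\irr}_cS,
\end{equation}
where $F_\bullet A$ is given by Theorem \ref{thm:point}. If $b_1,\ldots,b_r$ are the jumps of $F_\bullet A$, counted with multiplicity, then
\begin{equation}
\label{eq:sum}
 R_a(A\otimes S)\simeq\bigoplus_iR_{a-b_i}S .
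\end{equation}

\begin{prop}
\label{prop:strict}
Every morphism $\varphi:\cP_1\to\cP_2$ of induced objects is strictly compatible with the filtrations {\rm(\ref{eq:prod})}.
\end{prop}
\pf
Write $\cP_i=\cA_i\boxtimes\cS_i$, and put $\cA=\cA_2^\vee\otimes\cA_1$. Then $\varphi$ corresponds to a morphism $\cA\boxtimes\cS_1\to\cS_2$. By Lemma \ref{lem:factor}, this factors through $\overline\cA\boxtimes\cS_1$ for a rescalable quotient $\overline\cA$ of $\cA$. The map $A\to\overline A$ preserves $F$, and $F=F^{\irr}$ on $\overline A$. The morphism $\overline\cA\boxtimes\cS_1\to\cS_2$ is filtered by Proposition \ref{prop:known}. Hence $\varphi$ is filtered.

Choose a bigrading of $A_i$ which splits both $F$ and $W$. With Proposition \ref{prop:known}, it shows that the filtration induced on $\Gr^WP_i$ is the filtration (\ref{eq:prod}) of the induced object $\Gr^W\cA_i\boxtimes\Gr^W\cS_i$. These objects are semisimple. So for $\bar\varphi=\Gr^W\varphi$, there is a morphism $\chi:\Gr^W\cP_2\to\Gr^W\cP_1$ with $\bar\varphi\chi\bar\varphi=\bar\varphi$. By the first paragraph, $\chi$ is filtered. Therefore $\bar\varphi$ is strict.

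Let $y$ be a local section of $\varphi(P_1)\cap F_aP_2\cap W_wP_2$. Since $\varphi$ is strict for $W$, the class of $y$ in $\Gr^W_wP_2$ is in the image of $\bar\varphi$. Hence there is a local section $x$ of $F_aP_1\cap W_wP_1$ with $y-\varphi(x)\in W_{w-1}P_2$. By induction on $w$, we obtain $y\in\varphi(F_aP_1)$.
\qed

Let $\cT\in\sI(X)$. Take any epimorphism $\cP\to\cT$ and any monomorphism $\cT\to\cP'$, with $\cP$ and $\cP'$ induced. By Proposition \ref{prop:strict},
\begin{equation}
\label{eq:def}
 F_aT:=\mathop{\rm Im}(F_aP\to T)=T\cap F_aP' .
\end{equation}
The first expression does not involve $\cP'$, and the second does not involve $\cP$. So $F$ is independent of both. It is a good filtration, as a quotient of a good filtration.

For a morphism $\cT_1\to\cT_2$, apply Proposition \ref{prop:strict} to the composite $\cP_1\to\cT_1\to\cT_2\to\cP_2'$. This gives (ii). The epimorphism $\cP_1\boxtimes\cP_2\to\cT_1\boxtimes\cT_2$ gives (v), by Theorem \ref{thm:point} and Proposition \ref{prop:known}. Conversely, (i), (ii) and (v) force (\ref{eq:prod}) and (\ref{eq:def}). This is the uniqueness claim.

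\subsection{Comparison with $F^{\irr}$}

\begin{lem}
\label{lem:filtered}
Let $\cT_1$ and $\cT_2$ be rescalable at $0$. Every morphism $\varphi:\cA\boxtimes\cT_1\to\cT_2$ maps $F^{\HN}_bA\otimes F^{\irr}_aT_1$ into $F^{\irr}_{a+b}T_2$.
\end{lem}
\pf
Let $m\in\cM(\cA)\cap V_b\cG(\cA)$. Consider the map
\[
 \resc\cM(\cT_1)\longrightarrow\resc\cM(\cT_2),\qquad
 x\longmapsto\resc\varphi(\resc m\otimes x).
\]
On $\lambda\ne0$, the filtrations $V$ are the $V$-filtrations of $\cD$-modules, indexed by real parts. These are preserved by morphisms, and are compatible with the tensor product by a connection with a regular pole along $\tau=0$. So the map sends $V_a$ into $V_{a+b}$ on $\lambda\neq0$. It does so everywhere, because $\resc\cM(\cT_2)/V_{a+b}$ has no $\lambda$-torsion. Its restriction to $\lambda=\tau$ is $\varphi(m(1)\otimes-)$, and the claim follows from (\ref{eq:irr}).
\qed

Let us prove (i). Suppose that $\cT$ is rescalable at $0$, and take (\ref{eq:pres}). For every test functor $\omega$, the objects $\omega\cT$, $\omega\cS$ and $\omega\cS'$ are split, by Lemma \ref{lem:at0} and Theorem \ref{thm:point}. We apply Lemma \ref{lem:factor} to the morphisms
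\[
 \cA\boxtimes\cS\longrightarrow\cT,\qquad \cA'^\vee\boxtimes\cT\longrightarrow\cS' .
\]
It allows us to assume that $\cA$ and $\cA'$ are split, so that $F=F^{\HN}$ on $A$ and $A'$. By Lemma \ref{lem:filtered}, both maps in $P\to(T,F^{\irr})\to P'$ are filtered. By (\ref{eq:def}), we obtain $F\subset F^{\irr}\subset F$.

\subsection{Functoriality}

We fix (\ref{eq:pres}) as in Theorem \ref{thm:split}. By (\ref{eq:sum}) and Proposition \ref{prop:known}, properties (iii), (iv), (vi) and (vii) hold for induced objects. For (vii), we use here Lemma \ref{lem:at0}, (i) and (v) to identify the filtration on the nearby and vanishing cycles. The hypotheses of (vi) and (vii) pass from $T$ to $S$ and $S'$, by the condition on simple subquotients.

We need two observations. First, if $\cT$ is pure, the epimorphism $\Gr^W\cP\to\cT$ splits in $\sI(X)$. Hence the four properties hold for pure objects. The second observation is the following lemma.

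\begin{lem}
\label{lem:transfer}
Let $\Phi$ be a covariant or contravariant functor which lifts an additive functor on $\cD$-modules. Let $F'$ be filtrations of $\Phi P$, $\Phi T$ and $\Phi P'$ which are preserved by the maps induced by {\rm(\ref{eq:pres})}. If $F'=F_{a+\bullet}$ on $\Phi P$ and $\Phi P'$, then $F'=F_{a+\bullet}$ on $\Phi T$.
\end{lem}
\pf
The maps in (\ref{eq:pres}) split on $\cD$-modules. So $\Phi\cT$ is a quotient of one of $\Phi\cP$, $\Phi\cP'$, and a subobject of the other. By (ii), the former gives $F_{a+\bullet}\subset F'$, and the latter gives $F'\subset F_{a+\bullet}$.
\qed

\subsubsection{Direct image}

The image of $f^j_\dagger R_aT\to(f^j_\dagger T)[\lambda^{\pm1}]$ is the Rees module of a filtration $F'$ which is functorial in $\cT$. By Lemma \ref{lem:transfer}, this image is $R_a(f^j_\dagger T)$. We obtain natural maps
\begin{equation}
\label{eq:push}
 f^j_\dagger R_aT\longrightarrow R_a(f^j_\dagger T).
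\end{equation}
By (ii) on $X$ and on $Y$, both sides are cohomological functors of $\cT$, and (\ref{eq:push}) commutes with the connecting morphisms. It is an isomorphism for pure objects. The five lemma and induction on the length of $W$ give (iii).

\subsubsection{Duality and non-characteristic inverse image}

If $f$ is non-characteristic for $T$, it is strictly non-characteristic for $\cM(\cS)$ and $\cM(\cS')$ by \cite[\S6.5.5]{M-res}, and hence for $\cM(\cT)$. So $f^*\cT$ is defined.

For pure $\cT$, the complexes $\DD(R_{<1-a}T)$ and $Lf^*R_aT$ are concentrated in degree $0$ and have no $\lambda$-torsion. This property is stable under extensions, and so it holds for all $\cT$ by (ii). Thus the two complexes are the Rees modules of functorial filtrations on $\DD T$ and $f^*T$. Lemma \ref{lem:transfer} gives (iv) and (vi).

\subsubsection{The regular case}

By (iii) for the graph embedding, we may assume that $g$ is a coordinate $t$. Let $V$ now denote the $V$-filtration along $t$, with $-\partial_tt-c$ nilpotent on $\Gr^V_c$. We apply Lemma \ref{lem:transfer} to the nearby and vanishing cycle functors $\Gr^V_c$ $(-1\le c\le0)$, with the induced filtrations as $F'$. This gives the second claim of (vii).

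For the first claim, we must check that $\bigoplus_j(F_{a+j}\cap V_c)T\,\lambda^j$ is coherent over $V\cR_X$, and that
\[
 t(F_b\cap V_c)T=(F_b\cap V_{c-1})T\quad(c<0),\qquad
 \partial_tF_b\Gr^V_cT=F_{b+1}\Gr^V_{c+1}T\quad(c>-1).
\]
Both $F$ and $V$ on $T$ are induced from $P'$. This gives the coherence. It also gives the first equality, because $t:V_c\to V_{c-1}$ is bijective on $T$ and on $P'$ for $c<0$.

Let $c>-1$. The operator $\partial_t:\Gr^V_c\to\Gr^V_{c+1}$ is bijective on $T$, and is a filtered isomorphism on $P'$, with the shift by one. Suppose that the filtration of $\Gr^V_cT$ is induced from $\Gr^V_cP'$. Then
\[
 \partial_tF_b\Gr^V_cT\subset F_{b+1}\Gr^V_{c+1}T
 \subset\Gr^V_{c+1}T\cap F_{b+1}\Gr^V_{c+1}P'=\partial_tF_b\Gr^V_cT .
\]
This gives the second equality for $c$, and the supposition for $c+1$. For $-1<c\le0$, the supposition follows from the second claim of (vii) and from (ii). This proves (vii), and completes the proof of Theorem \ref{thm:main}.
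\qed

\section{Counterexamples}

\subsection{Variations on a disc}

For $c\in\R$, let $\mathcal L_c$ be the polarized integrable twistor structure of rank one and weight $0$, with a unit generator $m$ such that $\lambda\partial_\lambda m=cm$. Its rescaling comes from a unitary local system on $\C^*$. So it is rescalable, and $F^{\irr}$ jumps at $c$ by Lemma \ref{lem:HN}.

\begin{prop}
\label{prop:disc}
There exist polarized integrable twistor structures $\cA_0,\ldots,\cA_5$ of rank $5$ and weight $0$ such that the following holds.
\begin{itemize}
\item For each $k$, $\cA_k$ and $\cA_{k+1}$ are fibers of one polarized integrable variation of pure twistor structure on a disc.
\item $\cA_0\simeq\mathcal L_1\oplus\mathcal L_2\oplus\cB$ and $\cA_5\simeq\mathcal L_0\oplus\mathcal L_3\oplus\cB$, where $\cB$ is a sum of objects $\mathcal L_c$.
\end{itemize}
\end{prop}
\pf
Let $H$ have a basis $v_k$ $(k\in\Z/5)$, with the Hermitian form
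\[
 \langle v_k,v_k\rangle=1,\qquad
 \langle v_k,v_{k\pm1}\rangle=0,\qquad
 \langle v_k,v_{k\pm2}\rangle=-2.
\]
The eigenvalues of the Gram matrix are $-3$, and $2\pm\sqrt5$ with multiplicity two each. So the signature is $(2,3)$. Let $N$ be the self-adjoint operator defined by
\[
 \langle Nv_k,v_l\rangle=
 \begin{cases}
 \langle v_k,v_l\rangle&(k=0\mbox{ or }l=0),\\
 0&(\mbox{otherwise}).
 \end{cases}
\]
Then $Nv_0=v_0$, $Nv_1=0$, and $\langle Nv_k,v_{k+1}\rangle=0$ for all $k$.

Let $(p,q)$ be a pair of positive lines with $\langle p,q\rangle=\langle Np,q\rangle=0$. We set
\[
 H_0=p,\qquad H_1=(p+q)^\perp,\qquad H_2=q .
\]
The form has sign $(-1)^j$ on $H_j$. So this is a polarized complex Hodge structure, with the increasing filtration $p\subset q^\perp\subset H$. Its twistor structure is given by $\cM=\bigoplus_j\lambda^jH_j[\lambda]$, with the pairing $\langle m(\lambda),m'(-\lambda)\rangle$ on $|\lambda|=1$.

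We equip it with the connection $d+N\,d\lambda/\lambda$. Since $Np\subset q^\perp$, the operator $\lambda^2\nabla_{\partial_\lambda}$ preserves $\cM$. Since $N$ is self-adjoint, the pairing is flat. We obtain a polarized integrable twistor structure $\cA(p,q)$. Let $\cA_0,\ldots,\cA_5$ correspond to the pairs of lines spanned by
\[
 (v_0,v_1),\ (v_2,v_1),\ (v_2,v_3),\ (v_4,v_3),\ (v_4,v_0),\ (v_1,v_0).
\]

The step from $\cA_k$ to $\cA_{k+1}$ keeps $v_{k+1}$ and replaces $v_k$ by $v_{k+2}$. The plane spanned by $v_k$ and $v_{k+2}$ has signature $(1,1)$, so its positive lines form a disc. This plane is orthogonal to $v_{k+1}$ and to $Nv_{k+1}$. We let the moving line run through the disc, using the conjugate complex structure if that line is $q$. Then $p\subset q^\perp\subset H$ is a holomorphic flag, and it satisfies Griffiths transversality because one of $p$ and $q^\perp$ is constant. Since $N$ is constant, the objects $\cA(p,q)$ form an integrable variation.

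For the first and the last pair, $N$ preserves each $H_j$. An eigenvector $v\in H_j$ with eigenvalue $e$ gives the summand $\mathcal L_{j+e}$, generated by $\lambda^jv$. The space $H_1$ is the same for both pairs, and it contributes $\cB$. The lines $p$ and $q$ contribute $\mathcal L_1\oplus\mathcal L_2$ for the first pair, and $\mathcal L_0\oplus\mathcal L_3$ for the last.
\qed

Let us deduce Theorem \ref{thm:disc}. By (vi) for the inclusions of points, the filtration of a variation would consist of subbundles, whose fibers are the filtrations of the fibers. Then $\cA_0,\ldots,\cA_5$ would all have the same jumps, with multiplicities. This contradicts (i) for $\cA_0$ and $\cA_5$.

\subsection{Two further examples}
\label{ss:other}

\subsubsection{The filtration does not depend only on the $\Rt$-module}

Consider the trivial connection with a flat basis $e_1,e_2$. Let $\cM$ be the $\C[\lambda]$-module generated by $e_1+\lambda^{-1}e_2$ and $e_2$. It is stable under $\lambda^2\partial_\lambda$. We extend it to $\infty$ in two ways.

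Take first the frame $\lambda e_1,\lambda^{-1}e_2$ at $\infty$, and let $W_{-1}$ be the line subbundle spanned by $e_2$. Take next the frame $e_1,e_2$, and let $W_{-1}$ be spanned by $e_1$. In both cases $W_{-1}$ has degree $-1$ and the quotient has degree $1$. The graded pieces are complex Hodge structures of rank one, so we obtain two objects of $\sI(\pt)$.

The graded modules are generated by $e_2,e_1$ in the first case, and by $\lambda e_1,\lambda^{-1}e_2$ in the second. So (i) and (ii) force the jumps $\{0,0\}$ and $\{1,-1\}$ respectively, although the module $\cM$ is the same. The jumps of $F^{\HN}$ are $\{0,0\}$. Hence $F^{\HN}$ is not exact, and the correction in \S\ref{sec:point} is necessary.

\subsubsection{Non-integrable objects}

Let $X$ be an elliptic curve, with a holomorphic one form $\eta\ne0$. The flat bundle $(\cO_X,d+\eta)$ underlies a pure twistor $\cD$-module by (H1) and (H2), and its de Rham cohomology vanishes. A filtration satisfying (vi) would have a single jump. The $E_1$-term in (iii) for $X\to\pt$ would then be $\bigoplus H^q(X,\Omega^p_X)\neq0$. So Theorem \ref{thm:main} fails without integrability.

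\end{document}
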